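\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{fullpage}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\TT}{{\mathbb{T}}}
\newcommand{\CP}{{\mathbb{CP}}}
\renewcommand{\SS}{{\mathbb{S}}}
\newcommand{\hook}{{\lrcorner\,}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Non-Hamiltonian Torus Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
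We prove three classification theorems for non-Hamiltonian symplectic actions on closed manifolds. First, a faithful representation of a $k$-torus on $\C^n$ occurs at a fixed point of an action with no Hamiltonian circle subgroup exactly if its weights lie in no closed half-space and $k\leq n-2$. Second, a group is the fundamental group of a six-manifold carrying a non-Hamiltonian circle action with isolated fixed points exactly if it is an extension of $\Z$ by a finitely presented group. Third, every compact integral affine orbifold is the leaf space of a Poisson manifold of strong compact type. We also solve a problem of Henigman and Karshon on free circle actions with contractible orbits. None of the proofs uses the Torelli theorem for K3 surfaces.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

In this paper, we study symplectic torus actions on closed manifolds that are not Hamiltonian, although they have fixed points or contractible orbits. We determine which isotropy representations such actions can have, which fundamental groups occur for circle actions, and which spaces can take the place of the moment image.

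Our starting point is the question of what forces a symplectic action to be Hamiltonian. On a K\"ahler manifold, a fixed point is enough \cite{Fr}. McDuff showed that this fails for symplectic six-manifolds, using an example with fixed tori \cite{Mc}. Kotschick constructed a free circle action with contractible orbits \cite{Ko}. Tolman then constructed a non-Hamiltonian circle action with $32$ isolated fixed points \cite{T}, using the theory of tame circle actions of Tolman and Watts \cite{TW}; Jang and Tolman obtained every even number of fixed points from ten on \cite{JT}. These last three constructions rest on the Torelli theorem, and their reduced spaces are K3 surfaces or K3 orbifolds. It has been unclear whether the phenomenon is tied to this special geometry. Indeed, Henigman and Karshon recently asked for a free symplectic circle action with contractible orbits on a closed six-manifold whose reduced space is not homeomorphic to a K3 surface \cite[Problem 8.3]{HK}. We will see that the phenomenon is very general.

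To state our results, we need some terminology. Let a torus $T=\R^k/\Z^k$, with $k\geq1$, act symplectically on $(M,\omega)$, and let $\xi_M$ be the vector field generated by $\xi\in\R^k$. A moment map satisfies $\xi_M\hook\omega=-d\langle\Psi,\xi\rangle$. We say that the action is {\bf totally non-Hamiltonian} if no circle subgroup has a real-valued moment map. It has {\bf contractible orbits} if every loop in an orbit is contractible in $M$.

\begin{theorem}\label{t:local}
Fix a faithful representation of a $k$-dimensional torus $T$ on $\C^n$. It is the isotropy representation at a fixed point of a totally non-Hamiltonian symplectic $T$-action on a closed, connected manifold exactly if its weights lie in no closed half-space and $k\leq n-2$.
\end{theorem}

Both conditions were known to be necessary \cite{Mc,Ki}; the theorem says that there is no other obstruction at a single fixed point. In particular, for $n\geq3$, every list of $n$ relatively prime integers containing both signs occurs for a non-Hamiltonian circle action. In the largest possible rank we can also control the whole fixed set.

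\begin{theorem}\label{t:rank}
Given $n\geq3$, there exist closed, connected, symplectic $2n$-manifolds with effective, totally non-Hamiltonian actions of an $(n-2)$-torus of each of the following kinds.
\begin{enumerate}
\item The fixed set is finite and non-empty, and at each fixed point any $n-2$ of the $n$ weights are linearly independent.
\item The action is free and has contractible orbits.
\end{enumerate}
If $n=3$, then in (2) there is a circle-valued moment map, and we may choose the reduced space to have Euler characteristic $12m$ for any $m\geq2$, or to have second Betti number $14$.
\end{theorem}

Claim (1) shows that Kim's theorem \cite{Ki}, that an effective symplectic action of an $(n-1)$-torus with a fixed point is Hamiltonian, is sharp in every dimension in a strong sense. Taking products of six-dimensional examples gives totally non-Hamiltonian actions with fixed points only in rank at most $n/3$. The last claim solves \cite[Problem 8.3]{HK}. It also lowers from $22$ to $14$ the upper bound for the least possible second Betti number of a reduced space, which is the subject of \cite[Question 8.4]{HK}.

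A closed, connected manifold with a Hamiltonian circle action with isolated fixed points is simply connected \cite{Li}. The non-Hamiltonian case is as different from this as it could be.

\begin{theorem}\label{t:groups}
Given a group $G$ and $n\geq3$, the following are equivalent.
\begin{enumerate}
\item $G$ is the fundamental group of a closed, connected, symplectic $2n$-manifold with a non-Hamiltonian symplectic circle action whose fixed set is finite and non-empty.
\item $G$ is the fundamental group of a closed, connected, symplectic $2n$-manifold with a free symplectic circle action with contractible orbits.
\item $G\cong K\rtimes\Z$ for a finitely presented group $K$.
\end{enumerate}
\end{theorem}

Finally, the moment map of Kotschick's example takes values in a circle. More generally, one can ask for a moment map with values in a compact integral affine manifold and with simply connected fibres. The orbit space is then a Poisson manifold of {\bf strong compact type}, that is, its source-simply connected symplectic groupoid is compact. Crainic, Fernandes, and Mart\'inez Torres developed the theory of these manifolds, and showed that their leaf spaces are integral affine orbifolds \cite{CFM1,CFM2}. Examples have been scarce. Mart\'inez Torres realised a circle as a leaf space \cite{MT}, and Zwaan realised the strongly integral affine circles and two-tori \cite{Zw}; in both cases the leaves are K3 surfaces.

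\begin{theorem}\label{t:affine}
Every compact, connected, effective integral affine orbifold is the leaf space, with its induced integral affine structure, of a Poisson manifold of strong compact type.
\end{theorem}

We do not determine which \emph{complete} lists of fixed-point data occur. In particular, the actions in Theorem~\ref{t:local} may have other fixed components of positive dimension.

The first three theorems come from one construction. Mumford's degenerations of abelian varieties \cite{Mu} carry torus actions with isolated fixed points. These actions are totally non-Hamiltonian, because they translate the smooth fibres. The manifolds are not compact, but their ends are flat torus bundles, and so closing them up is a question about monodromy. The following lemma answers that question, at the cost of one dimension of the torus.

Let $F=\R^{2d}/\Z^{2d}$, with coordinates $(x,\vartheta)$ and symplectic form $\omega_F=\sum_i dx_i\wedge d\vartheta_i$. Given a symmetric integer matrix $S$ and a vector $\delta\in\Z^{2d}$, define elements of $\Sp(2d,\Z)$ by
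$$A_S(x,\vartheta)=(x,\vartheta-Sx)\quad\text{and}\quad\tau_\delta(z)=z-\omega_F(z,\delta)\,\delta.$$
Fix a primitive sublattice $L\subset\{0\}\times\Z^d$ of rank $d-1$, and let $L^\perp\subset\Z^{2d}$ be its symplectic orthogonal. Then $L^\perp/L$ is a unimodular symplectic lattice of rank two. Call $\delta\in L^\perp$ {\bf admissible} if its image in $L^\perp/L$ is primitive.

\begin{lemma}\label{l:words}
If the entries of $S$ are even, then there are admissible $\delta_1,\dots,\delta_m$ such that $A_S\,\tau_{\delta_1}\cdots\tau_{\delta_m}=1$.
\end{lemma}

\begin{proof}
Given an admissible $\delta$, choose $\delta'\in L^\perp$ with $\omega_F(\delta',\delta)=1$. Then $\delta'$ is admissible, and a calculation in the plane spanned by $\delta$ and $\delta'$ gives
\begin{equation}\label{e:twelve}
(\tau_\delta\tau_{\delta'})^6=1.
\end{equation}
Hence, the products of the $\tau_\delta$ with $\delta$ admissible form a group. It is enough to show that $A_S$ lies in this group.

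After a change of basis, $L$ is spanned by $(0,e_2),\dots,(0,e_d)$. If $u\in\Z^d$ has first entry $1$, then $(0,u)$ is admissible and $\tau_{(0,u)}=A_{uu^t}$. The matrices $uu^t$ with $u=e_1$, $e_1\pm e_i$, and $e_1+e_i+e_j$ generate an additive group that contains every symmetric matrix with even entries. Since $S\mapsto A_S$ is a homomorphism, the claim follows.
\end{proof}

\section{Periodic Toric Manifolds}\label{s:periodic}

In this section we construct the local models. They are symplectic versions of Mumford's degenerations, and we describe them by their moment images.

\begin{definition}\label{d:periodic}
Let $S$ be a positive definite symmetric integer $d\times d$ matrix. An {\bf $S$-periodic polyhedron} is a set
$$\Delta=\{(x,h)\in\R^d\times\R\mid h\geq\varphi(x)\},$$
where $\varphi$ is locally the maximum of finitely many affine functions with rational slopes, and $\varphi(x)-\frac12\langle Sx,x\rangle$ is $\Z^d$-periodic. It is {\bf Delzant} if the primitive edge vectors at each vertex form a basis of $\Z^{d+1}$.
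\end{definition}

The function $\varphi$ is convex and grows quadratically. Hence, the proper faces of $\Delta$ are bounded, and each inward normal has positive last entry. Moreover, $\Delta$ is invariant under the integral affine action of $\Z^d$ given by
$$\gamma_\lambda(x,h)=\big(x+\lambda,\ h+\langle S\lambda,x\rangle+\tfrac12\langle S\lambda,\lambda\rangle\big),$$
which preserves the function $y:=h-\frac12\langle Sx,x\rangle$.

Given $A\in\Sp(2d,\Z)$, let $F_A$ be the quotient of $\R\times F$ by $(s+1,z)\sim(s,Az)$. A {\bf flat end with monodromy $A$} is a manifold $(y_0,\infty)\times F_A$ with the symplectic form $dy\wedge ds+\omega_F$. The {\bf zero loop} in it is the loop on which $y$ is constant and $z=0$.

\begin{proposition}\label{p:model}
Given an $S$-periodic Delzant polyhedron $\Delta$, there exists a connected symplectic manifold $U_\Delta$ of dimension $2d+2$ with a symplectic action of $T^d=\R^d/\Z^d$ so that the following hold.
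\begin{enumerate}
\item The complement of a compact subset of $U_\Delta$ is a flat end with monodromy $A_S$, on which $T^d$ acts by translating $\vartheta$.
\item Each $\Z^d$-orbit of vertices of $\Delta$ gives a fixed point. Its weights are the projections to $\Z^d$ of the primitive edge vectors, and any $d$ of them are linearly independent.
\item If no projected edge vector vanishes on the Lie algebra of a subtorus $T\subseteq T^d$, then these are the only points fixed by $T$.
\item The map from the fundamental group of the end to $\pi_1(U_\Delta)$ is onto. Its kernel is normally generated by the zero loop and $\{0\}\times\Z^d\subset\pi_1(F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider $\Delta\times T^d\times\R/\Z$, with coordinates $(x,h,\theta,s)$ and the form $\sum_idx_i\wedge d\theta_i+dh\wedge ds$. Collapsing the circles normal to the facets gives the symplectic toric manifold $N_\Delta$ with moment image $\Delta$; see \cite{Le}. The action of $\Z^d$ lifts by
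$$(x,h,\theta,s)\mapsto\big(\gamma_\lambda(x,h),\ \theta-sS\lambda,\ s\big).$$
This lift is symplectic, free, and proper, and it commutes with translations of $\theta$. Let $U_\Delta:=N_\Delta/\Z^d$.

For large $y_0$, the set $\{y>y_0\}$ lies in the interior of $\Delta$, and its complement in $\Delta$ is compact modulo $\Z^d$. Regard $s$ as a real number, and let $\vartheta:=\theta+sSx$. Since $S$ is symmetric,
$$\sum_idx_i\wedge d\theta_i+dh\wedge ds=\sum_idx_i\wedge d\vartheta_i+dy\wedge ds.$$
In the new coordinates, $\lambda\in\Z^d$ translates $x$ by $\lambda$ and fixes $y$, $s$, and $\vartheta$. Replacing $s$ by $s+1$ changes $\vartheta$ by $Sx$. This proves Claim (1).

The vertical vector $(0,1)$ is a combination of the edge vectors at any vertex, and all the coefficients are positive because each inward normal has positive last entry. Thus the only linear relation among the projected edge vectors involves all of them. This proves Claim (2). A point of $U_\Delta$ is fixed by a subtorus exactly if its lifts to $N_\Delta$ are. Since each face of positive dimension contains an edge, Claim (3) follows.

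Finally, $N_\Delta$ is simply connected because $\Delta$ is contractible and has a vertex. So $\pi_1(U_\Delta)=\Z^d$. The zero loop and the loops in the $\vartheta$ directions lift to loops in $N_\Delta$, while the loops in the $x$ directions give the deck transformations. This proves Claim (4).
\end{proof}

\begin{remark}\label{r:nodal}
Let $d=1$, $S=1$, and $\varphi(x)=\max_{\lambda\in\Z}(\lambda x-\lambda^2/2)$. This polyhedron is Delzant and has one orbit of vertices. We denote the resulting four-manifold by $U_1$. It is a neighbourhood of a nodal fibre in an elliptic surface, and its Euler characteristic is $1$.
\end{remark}

The next lemma shows that the shape of one vertex can be prescribed.

\begin{lemma}\label{l:vertex}
Let $C\subset\R^{d+1}$ be the cone spanned by a basis of $\Z^{d+1}$, and assume that $(0,1)$ lies in its interior. Then there exist a matrix $S$ with even entries and an $S$-periodic Delzant polyhedron that agrees with a translate of $C$ near one of its vertices.
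\end{lemma}

\begin{proof}
Write $C=\{h\geq\varphi_0(x)\}$, and choose $c$ with $|\varphi_0(x)|\leq c|x|$ for all $x$. Fix an integer $N>2c$, let $S$ be $N$ times the identity, and define
$$\varphi(x):=\tfrac N2|x|^2+\max_{\lambda\in\Z^d}\big(\varphi_0(x-\lambda)-\tfrac N2|x-\lambda|^2\big).$$
The maximum is locally finite, and the region $\Delta$ above the graph of $\varphi$ is $\bigcap_\lambda\gamma_\lambda(C)$. So $\Delta$ is an $S$-periodic polyhedron. At $x=0$, every term with $\lambda\neq0$ is negative. Hence, $\Delta$ agrees with $C$ near the origin.

It remains to resolve the other vertices. The normal fan of $\Delta$ is the cone over a decomposition of $\R^d\times\{1\}$ into rational polytopes of bounded diameter, and $\Z^d$ acts on this decomposition by translations. For each positive integer $r$, the polyhedron $\frac1r\Delta$ is $r S$-periodic. Taking $r$ large and even, we may therefore assume that $S$ has even entries and that no cone of the fan contains two distinct non-zero points of one $\Z^d$-orbit. The last property persists under subdivision.

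Let $\nu$ be a primitive lattice vector in the support of the fan. The faces of $\Delta$ on which $\nu$ and its translates attain their minima are pairwise disjoint. Cut each of them off by the same small amount. This gives an $S$-periodic polyhedron whose fan is obtained by star subdivision along every vector in the orbit of $\nu$. There are finitely many orbits of cones, so the usual resolution procedure \cite[\S11.1]{CLS} applies one orbit at a time. We first subdivide along the rays to make the fan simplicial, and then subdivide the cones that are not unimodular. After finitely many steps the polyhedron is Delzant. No step changes a unimodular cone, so the vertex with cone $C$ survives.
\end{proof}

\section{Closing Up the Models}\label{s:closing}

We now embed these models in closed manifolds, and prove Theorems~\ref{t:local} and~\ref{t:rank}. As in the introduction, $L\subset\{0\}\times\Z^d$ is a primitive sublattice of rank $d-1$, where $d\geq2$. Let $T_L\subset T^d$ be the corresponding subtorus.

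\begin{proposition}\label{p:closing}
There exists a closed, connected symplectic manifold $M$ of dimension $2d+2$ with an effective, totally non-Hamiltonian $T_L$-action of each of the following kinds.
\begin{enumerate}
\item The action is free.
\item Given an $S$-periodic Delzant polyhedron $\Delta$, where $S$ has even entries, $M$ contains $\{y<y_1\}\subset U_\Delta$ as an invariant open subset for some large $y_1$, and the action is free elsewhere.
\end{enumerate}
In each case, $M$ contains an invariant symplectic copy of $(F,\omega_F)$ with equivariantly trivial normal bundle, on which $T_L$ acts by translations. Moreover, this copy induces isomorphisms
$$\Z^{2d}/L^\perp\cong\pi_1(M\smallsetminus F)\cong\pi_1(M).$$
\end{proposition}

\begin{proof}
Given an admissible $\delta$, choose $\delta'$ as in the proof of Lemma~\ref{l:words}. The lattice $\Z^{2d}$ is the orthogonal sum of the plane spanned by $\delta',\delta$ and a unimodular lattice that contains $L$. Correspondingly, $F$ is the product of a two-torus and a torus $F'$ of dimension $2d-2$. Let $U_\delta:=U_1\times F'$, where $U_1$ is as in Remark~\ref{r:nodal}, and let $T_L$ act by translations of $F'$. This action is free. By Proposition~\ref{p:model}, $U_\delta$ has a flat end with monodromy $\tau_\delta$, on which $T_L$ acts by translations. The inclusion of the end kills the zero loop and $\delta$.

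Now choose a relation $A_1\cdots A_m=1$. In case (1), each $A_i$ is to be $\tau_\delta$ for an admissible $\delta$. In case (2), one of them is to be $A_S$ instead; this is possible by Lemma~\ref{l:words}. By appending relations of the form \eqref{e:twelve}, we may assume that the vectors $\delta$ that occur generate $L^\perp$. To see this, let $a,b\in L^\perp$ satisfy $\omega_F(a,b)=1$, and use the pair $(a,b)$ together with the pairs $(a,b+\ell)$, where $\ell$ runs over a basis of $L$.

Let $\Sigma$ be a sphere with $m$ open discs removed. The relation defines a flat $F$-bundle over $\Sigma$ with monodromy $A_i$ around the $i$th disc. Give it the sum of $\omega_F$ and an area form on $\Sigma$. Each $A_i$ fixes $L$ pointwise, so $T_L$ acts freely and symplectically by translating the fibres. A collar of the $i$th boundary component is equivariantly symplectomorphic to a collar $\{y_1\leq y<y_1+\eps\}$ in a flat end with monodromy $A_i$. Glue in the set $\{y<y_1+\eps\}$ in $U_\delta$ or $U_\Delta$ along this collar. The result is a closed, connected symplectic manifold $M$ with a $T_L$-action. For each non-zero $\xi$, the form $\xi_M\hook\omega$ restricts to a non-zero constant one-form on a fibre $F$. Hence, it is not exact.

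The fundamental group of the flat bundle is generated by $\Z^{2d}$ and the $m$ zero loops. The glued pieces kill the zero loops and the vectors $\delta$, and in case (2) also $\{0\}\times\Z^d\subset L^\perp$. Since each $A_i$ acts trivially on $\Z^{2d}/L^\perp$, van Kampen's theorem gives $\pi_1(M)=\Z^{2d}/L^\perp$. If we remove a fibre, its meridian in the zero section is a product of conjugates of zero loops. So the same calculation applies to $M\smallsetminus F$.
\end{proof}

For the converse statements, we need the following lemma. Its first claim is due to McDuff \cite{Mc}.

\begin{lemma}\label{l:morse}
Let the circle act on a closed, connected symplectic manifold $(M,\omega)$. Assume that the action is symplectic but not Hamiltonian.
\begin{enumerate}
\item At each fixed point there is a positive weight and a negative weight.
\item If the fixed set is finite, then $\pi_1(M)\cong K\rtimes\Z$ for a finitely presented group $K$.
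\end{enumerate}
\end{lemma}

\begin{proof}
After adding a small invariant closed form to $\omega$ and rescaling, we may assume that $[\xi_M\hook\omega]$ is a primitive integral class. This does not change the weights. The associated infinite cyclic cover $\widetilde M$ is connected, and the action lifts to it with a proper moment map $\Psi$. This is a Morse--Bott function with even indices and coindices.

Fix a regular level $Z$. Moving up and down from $Z$, we obtain $\widetilde M$ by attaching disc bundles of even rank. A bundle of positive even rank does not change the number of components, and a bundle of rank zero adds one. Hence, $Z$ is connected, there is no local minimum above $Z$, and there is no local maximum below $Z$. Since the deck transformations translate $\Psi$, there is no local extremum at all. This proves Claim (1).

If the fixed points are isolated, then $K:=\pi_1(\widetilde M)$ is the quotient of $\pi_1(Z)$ by the attaching loops of the two-cells. Use the gradient flow of an invariant metric. Each attaching loop is then an orbit, traversed once. Under the flow towards $Z$, it either reaches $Z$ or converges to a fixed point; in the latter case it gives no new relation. Since $Z$ is compact, its orbits form finitely many free homotopy classes. Therefore, $K$ is finitely presented.
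\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
If the weights lie in a closed half-space, then they are all non-negative on some non-zero integral vector. By Lemma~\ref{l:morse}, the corresponding circle action is Hamiltonian. This always happens if $k\geq n$. If $k=n-1$, then the action is Hamiltonian by Kim's theorem \cite{Ki}.

Conversely, assume that $k\leq n-2$ and that the weights $w_1,\dots,w_n$ lie in no closed half-space. Then there is a primitive vector $c\in\Z^n$ with positive entries such that $\sum_ic_iw_i=0$. The representation embeds $T$ in the standard torus of $\C^n$, and its image lies in the kernel $T^d$ of the character $c$, where $d=n-1$. Choose a basis of $\Z^n$ whose last vector is $c$. In these coordinates, the moment cone $C$ of $\C^n$ satisfies the assumptions of Lemma~\ref{l:vertex}, and $T^d$ is the torus that translates $\theta$. Let $\Delta$ be the resulting polyhedron. Then $U_\Delta$ has a fixed point at which $T$ has the given representation. Since $k\leq d-1$, we can choose $L$ so that $T\subseteq T_L$. Now apply part (2) of Proposition~\ref{p:closing}, and restrict the action to $T$.
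\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rank}]
Let $d=n-1$, and let $\Delta$ be any polyhedron given by Lemma~\ref{l:vertex}. Only finitely many vectors occur as projected edge vectors. Choose a primitive $\chi\in\Z^d$ that is not in the span of any $d-1$ of them, and let $T_L$ be the kernel of the character $\chi$. By Proposition~\ref{p:model}, the fixed points of $T_L$ on $U_\Delta$ are given by the orbits of vertices, and any $d-1$ weights at such a point are linearly independent. Thus Claim (1) follows from part (2) of Proposition~\ref{p:closing}. Claim (2) follows from part (1), because $L\subset L^\perp$.

Now let $n=3$, and let $v$ generate $L$. The function $z\mapsto\omega_F(z,v)$ on $F$ is invariant under all of the monodromies, and on $U_\delta$ it depends only on the factor $F'$. So it defines a circle-valued moment map. The reduced space is made from a two-torus bundle over $\Sigma$ and one copy of $U_1$ for each boundary circle. If we use the relation $(\tau_a\tau_b)^{6(m-1)}(\tau_a\tau_{b+v})^6=1$, then its Euler characteristic is $12m$.

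Finally, we can glue in the same way when $\Sigma$ is a two-torus with twelve discs removed. Use the relation $(\tau_a\tau_b)^6=1$ around the discs, and the monodromies $\tau_b\inv\tau_{b+v}$ and $1$ along the generators of the torus. The classes $a$ and $b$ are killed by the glued pieces. Since $\tau_b\inv\tau_{b+v}(a)=a-v$, the class $v$ is trivial as well, so the orbits are contractible. The reduced space has Euler characteristic $12$ and the same fundamental group as the base torus. Hence, its second Betti number is $14$.
\end{proof}

\section{Fundamental Groups}\label{s:groups}

Next, we prove Theorem~\ref{t:groups}. Gompf realised each finitely presented group by killing finitely many loops with symplectic sums \cite{Go}. We cannot do that directly, because a finite set of relators for $K$ need not be invariant under the given automorphism. Instead, we write $K$ as the pushout of two surface groups along a fibre product. Fibre products are invariant and, as in Mihailova's construction \cite{Mi}, finitely generated.

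\begin{proposition}\label{p:groups}
Let $K$ be a finitely presented group, and let $G=K\rtimes\Z$. There exists a closed, connected, symplectic six-manifold with fundamental group $G$ and a non-Hamiltonian symplectic circle action whose fixed set is finite and non-empty. There also exists one on which the action is free and has contractible orbits.
\end{proposition}

We first represent automorphisms by diffeomorphisms of surfaces.

\begin{lemma}\label{l:lift}
Let $\psi$ be an automorphism of a group $\Pi$ with generators $g_1,\dots,g_m$. There exist a compact oriented surface $\Sigma^\circ$ with one boundary circle, a diffeomorphism $h$ of $\Sigma^\circ$ that is the identity near the boundary, and a surjection $\rho\colon\pi_1(\Sigma^\circ)\to\Pi$ that kills the boundary loop and satisfies $\rho\circ h_*=\psi\circ\rho$. Moreover, $g_1$ is the image of a simple loop.
\end{lemma}

\begin{proof}
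Map the free group of rank $2m$ onto $\Pi$ by sending its generators to the tuple $(g,1):=(g_1,\dots,g_m,1,\dots,1)$. Since both $g$ and $\psi(g)$ generate $\Pi$, there are Nielsen moves
$$(g,1)\to(g,\psi(g))\to(1,\psi(g))\to(\psi(g),1).$$
Hence, $\psi$ lifts to an automorphism of the free group. Regard this group as the fundamental group of a three-dimensional handlebody. Each Nielsen move is induced by permuting, rotating, or sliding handles, and this can be done away from a disc in the boundary. Let $\Sigma^\circ$ be the complement of this disc in the boundary.
\end{proof}

We will glue the following objects. A {\bf family} is a closed manifold $Y$ with a fibration $t\colon Y\to\R/\Z$ and a closed two-form $\alpha$ that is non-degenerate on the fibres. Given $\eps>0$, the form $\alpha+\eps\,dt\wedge d\theta$ on $Y\times\SS^1$ is symplectic, and the circle acts freely on the second factor.

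Assume that $\dim Y=5$. A {\bf neck} in $Y$ is a three-dimensional subbundle $N$ with trivial normal bundle on whose fibres $\alpha$ is non-degenerate. Then $N\times\SS^1$ is a symplectic submanifold, and it has an invariant neighbourhood that is equivariantly symplectomorphic to its product with a disc.

Suppose that two families contain the same bundle $N$ as a neck, and that their forms induce the same orientation on its fibres and the same class in $H^2(N;\R)$. The convex combinations of the two symplectic forms on $N\times\SS^1$ are then symplectic. By Moser's method, the two copies are equivariantly symplectomorphic by a map isotopic to the identity. So we can form the symplectic sum \cite{Go}: remove both copies, and identify the punctured neighbourhoods by an area-preserving inversion of the punctured disc. The circle actions fit together. If the meridian is contractible in the sum, then the fundamental group of the sum is the pushout of the two fundamental groups along $\pi_1(N\times\SS^1)$.

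\begin{proof}[Proof of Proposition~\ref{p:groups}]
We start with two surface bundles. Apply Lemma~\ref{l:lift} to the given automorphism of $K$. Let $P^\circ$ be the mapping torus of $(\Sigma^\circ,h)$. Close up $\Sigma^\circ$ with a punctured torus, extend $h$ by the identity, and let $P$ be the mapping torus of the resulting closed surface $\Sigma$. In the punctured torus, choose simple loops $a$ and $a'$ that cross once, and a point $\sigma$ near the boundary. The quotient $H$ of $\pi_1(P)$ by $a$ and $a'$ is also a quotient of $\pi_1(P^\circ)$, and it surjects onto $G$.

Let $Q\to P^\circ$ be the unit circle bundle of the vertical tangent bundle. The kernel $\Pi$ of $\pi_1(Q)\to\Z$ is finitely generated and surjects onto $K$. Since $K$ is finitely presented, the kernel of this surjection is normally generated by finitely many elements $r_i$. So the fibre product $\Pi\times_K\Pi$ is generated by the diagonal and the elements $(r_i,1)$, and hence is finitely generated. Moreover,
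$$\pi_1(Q)\times_G\pi_1(Q)=(\Pi\times_K\Pi)\rtimes\Z.$$
Choose simple loops $a_1$ and $b_1$ in $\Sigma^\circ$ that cross once. Apply Lemma~\ref{l:lift} to $\Pi\times_K\Pi$, using a first generator whose first component projects to $a_1$. Again close up the surface with a punctured torus. We obtain a closed surface $B$, a mapping torus $N\to\R/\Z$ with fibre $B$, and a surjection $\pi_1(N)\to\pi_1(Q)\times_G\pi_1(Q)$.

Since $Q$ is aspherical, the two components of this surjection are induced by fibre-preserving maps $N\to Q$. Let $p_1,p_2\colon N\to P^\circ$ be their projections. They have the following properties.
\begin{enumerate}
\item[(a)] The pullback of the vertical tangent bundle by each $p_j$ is trivial.
\item[(b)] The induced map $\pi_1(N)\to H\times_GH$ is onto.
\item[(c)] After a homotopy, $p_1$ maps a simple loop $b\subset B$ diffeomorphically onto $a_1$.
\end{enumerate}
Finally, choose disjoint, parallel, non-separating loops $c$ and $c'$ in the punctured torus in $B$.

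Next, we construct the families. Both $\Sigma$ and $B$ have genus at least two. By Thurston's argument \cite{Th}, there are closed two-forms $\eta$ on $P$ and $\zeta$ on $N$ that are positive on the fibres and represent the negatives of the vertical Euler classes. Choose a closed one-form $u$ on $P$, pulled back from the punctured torus, that vanishes on $P^\circ$ and near $\sigma$, and that is nowhere zero and has integral $1$ along each of $a$ and $a'$. Choose $w$ on $N$ in the same way for $c$ and $c'$. On the fibre product $W:=P\times_{\R/\Z}N$, let
$$\alpha:=\eta+A\zeta+\eps\,u\wedge w.$$
Take $A$ so large that $p_j^*\eta+A\zeta$ is positive on the fibres of $N$ for $j=1,2$, and then take $\eps>0$ small. Then $(W,\alpha)$ is a family. For each $j$, it contains the following four pairwise disjoint necks.
\begin{itemize}
\item The graph $N_j$ of $p_j$. By (a), its normal bundle is trivial and $\alpha$ restricts to a form cohomologous to $A\zeta$.
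\item The section $N_0:=\{\sigma\}\times N$, on which $\alpha$ restricts to $A\zeta$.
\item The three-tori $a\times c\times\R/\Z$ and $a'\times c'\times\R/\Z$. The vertical Euler classes vanish on them, so on each of them $\alpha$ is cohomologous to $\eps\,u\wedge w$.
\end{itemize}

We need one more family. The chain relation writes the identity in the mapping class group of $B$ as a product of positive Dehn twists along non-separating curves that normally generate $\pi_1(B)$. Multiplying conjugates of this relation, we obtain a Lefschetz fibration $f\colon Z\to S^2$ with fibre $B$ whose monodromy group is the full mapping class group; see \cite[Chapter 8]{GS}. Both $Z$ and the complement of a regular fibre are simply connected. By \cite[Theorem 10.2.18]{GS} and its proof, $Z$ has a symplectic form with symplectic fibres whose class is $-A\,c_1(Z)$ plus a class pulled back from $S^2$. Choose a loop $\gamma$ of regular values whose monodromy is that of $N$. Then
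$$\{(z,t)\in Z\times\R/\Z\mid f(z)=\gamma(t)\}$$
is a neck in the product family $Z\times\R/\Z$. It is isomorphic to $N$, and the form restricts to the class $A[\zeta]$. Its complement is a bundle over $\R/\Z$ with simply connected fibres.

Finally, let $M_0$ be a six-manifold given by Proposition~\ref{p:closing}, with its form multiplied by $\eps$. For the first claim, we take $M_0$ to have a finite, non-empty fixed set, as in the proof of Theorem~\ref{t:rank}. For the second claim, we take the action to be free. In suitable coordinates, the circle translates $\vartheta_2$ on $F\subset M_0$, and $\pi_1(M_0\smallsetminus F)=\pi_1(M_0)=\Z$ is generated by the loop in the $x_2$ direction. Set $t=x_2$ and $\theta=\vartheta_2$. Then $F$ is equivariantly symplectomorphic to the product of $\SS^1$ with either of the three-torus necks above.

For $j=1,2$, let $M_j$ be obtained from $W\times\SS^1$ by summing with $Z\times\R/\Z\times\SS^1$ along $N_0\times\SS^1$, and with a copy of $M_0$ along each of the two four-tori. In each of these sums, the meridian is contractible on the side that we add. The first sum kills $\pi_1(B)$. The other two kill $a$, $a'$, and the orbit. Hence, $\pi_1(M_j)=H$, and the inclusion of $N_j\times\SS^1$ induces the map given by $p_j$.

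Let $M$ be the sum of $M_1$ and $M_2$ along $N_1\times\SS^1$ and $N_2\times\SS^1$. We claim that the meridian of this sum is contractible. By (c), the torus $b_1\times b\subset\Sigma\times B$ meets $N_1$ transversely in exactly one point, and it misses the other three necks. So the meridian is conjugate to the commutator of two generators of this torus. One of them is $\{x\}\times b$, where $x\in b_1\smallsetminus a_1$. Move $x$ to a point near $\sigma$ along a path that avoids $a_1$, $a$, $a'$, and $\sigma$. This moves the loop, in the complement of all of the necks, into the region that is glued to $Z\times\R/\Z\times\SS^1$. There it is contractible. This proves the claim.

Therefore, $\pi_1(M)$ is the pushout of $H\leftarrow\pi_1(N)\to H$. By (b), the diagonal elements of $H\times_GH$ identify the two copies of $H$, and the remaining elements kill exactly the kernel of $H\to G$. So $\pi_1(M)\cong G$.

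The fixed points of $M$ are those of the four copies of $M_0$, and the orbits are contractible. The action is not Hamiltonian, because $M$ contains an invariant copy of $F$ on which $\xi_M\hook\omega$ is not exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:groups}]
A free symplectic circle action on a closed manifold is not Hamiltonian. So each of (1) and (2) implies (3), by Lemma~\ref{l:morse}. For the converse, multiply the manifolds in Proposition~\ref{p:groups} by $\CP^{n-3}$, on which the circle acts linearly with isolated fixed points, and take the diagonal action.
\end{proof}

\section{Integral Affine Moment Images}\label{s:affine}

Our last goal is to prove Theorem~\ref{t:affine}. We start with a flat family of tori whose monodromy contains the given affine holonomy, and we kill the fundamental group of the fibres by a Kummer construction.

A compact, connected, effective {\bf integral affine orbifold} of dimension $q$ is a quotient $\widetilde B/\Gamma$. Here, $\Gamma$ acts effectively, properly, and cocompactly on a simply connected manifold $\widetilde B$, and there is a local diffeomorphism $\dev\colon\widetilde B\to\R^q$ such that
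$$\dev(\gamma\cdot b)=A_\gamma\dev(b)+t_\gamma,\quad\text{where }A_\gamma\in\GL(q,\Z)\text{ and }t_\gamma\in\R^q.$$
Let $\Gamma$ act on $T=\R^q/\Z^q$ by the inverse transposes of the $A_\gamma$.

\begin{proposition}\label{p:affine}
There exist a symplectic manifold $(\widetilde M,\Omega)$ with a free, proper, cocompact symplectic action of $T\rtimes\Gamma$, and a $T$-invariant, $\Gamma$-equivariant fibre bundle $\mu\colon\widetilde M\to\widetilde B$, so that the following hold.
\begin{enumerate}
\item The map $\dev\circ\,\mu$ is a moment map for the $T$-action.
\item The fibres of $\mu$ are closed and simply connected.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $q\geq1$. We first make the holonomy integral. The group $\Gamma$ is finitely generated, so the cocycle condition $t_{\gamma\gamma'}=t_\gamma+A_\gamma t_{\gamma'}$ is a system of linear equations with integer coefficients in finitely many unknowns. Hence, $t=\sum_{j=1}^mr_jt^{(j)}$ for some $r\in\R^m$ and some cocycles $t^{(j)}$ with values in $\Z^q$. Let $\Gamma$ act on $V:=\Z^q\oplus\Z^m$ by
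$$\gamma\cdot(x,y)=\Big(A_\gamma x+\sum_jy_jt^{(j)}_\gamma,\ y\Big).$$
Then $\ell:=(\dev,r)\colon\widetilde B\to V_\R$ is equivariant. Let $\widehat T:=V_\R^*/V^*$, and let $T'\subset\widehat T$ be the subtorus whose Lie algebra annihilates $\Z^q\oplus\{0\}$. It is $\Gamma$-invariant, and $\widehat T/T'=T$.

Consider the torus
$$\TT:=(V_\R^*/V^*)\times(V_\R/V)\times(\R/\Z)^2,$$
with coordinates $(u,u',s,s')$ and the symplectic form $\alpha_0:=\sum_idu_i\wedge du_i'+ds\wedge ds'$. Its dimension is at least four, and $\Gamma$ acts on it linearly and symplectically, fixing $s$ and $s'$. Define a principal $\widehat T$-bundle over $\TT$ by letting $s\in\R$ and $z\in\widehat T$, and identifying $(s,z)$ with $(s+1,z-2u)$. It has the connection
$$\theta_0:=dz+2s\,du,$$
and $\Gamma$ acts on it equivariantly. The involution $-1$ of $\TT$ lifts by
$$(u,u',s,s',z)\mapsto(-u,-u',-s,-s',z).$$
This lift preserves $\theta_0$ and commutes with $\Gamma$. Because of the factor $2$, it fixes the fibre over each two-torsion point of $\TT$ pointwise.

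Pull all of this back to $\TT\times\widetilde B$. Let $E$ be the Lie algebra of $\TT$. Since the action on $\widetilde B$ is proper, we can choose $\alpha_0$-compatible complex structures $J_b$ on $E$ that depend smoothly and equivariantly on $b\in\widetilde B$. Let $|\cdot|_b$ be the associated norms. By cocompactness, there is $\eps>0$ so that, for each $b$, the balls $\{|v|_b<3\eps\}$ around the two-torsion points are embedded and disjoint. Let $\chi$ be a function of $|v|_b$ that is supported in these balls and equal to $1$ for $|v|_b\leq2\eps$.

On each ball, trivialise the principal bundle by parallel transport along rays. Then the involution is $(v,z)\mapsto(-v,z)$, and $\theta_0=dz+\lambda$, where $\lambda$ is a one-form in $v$ with linear coefficients. Define a new connection
$$\theta:=\theta_0-\chi\lambda;$$
it is equal to $dz$ for $|v|_b\leq2\eps$. Similarly, on each ball $\alpha_0=d\lambda_0$, where $\lambda_0=\frac12\alpha_0(v,dv)$. Let $\lambda_1$ be the average of $\lambda_0$ under the circle action $(v,b)\mapsto(e^{2\pi\tau J_b}v,b)$, and define
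$$\alpha:=\alpha_0+d\big(\chi(\lambda_1-\lambda_0)\big).$$
Since $\lambda_1-\lambda_0$ vanishes on the fibres over $\widetilde B$, the closed form $\alpha$ restricts to $\alpha_0$ on each fibre. For $|v|_b<2\eps$, it is invariant under the circle action and has moment map $\pi|v|_b^2$. Both $\theta$ and $\alpha$ are compatible with $\Gamma$ and the involution.

Now remove the sets $\{|v|_b<\eps\}$, divide by the involution, and collapse the orbits of $\SS^1/\{\pm1\}$ on the boundary. This is a cut \cite{Le}. It produces a smooth bundle $\mathcal X\to\widetilde B$, and $\alpha$ descends to a closed form on $\mathcal X$ that is non-degenerate on the fibres. The fibre $X$ is the blow-up of $\TT/\{\pm1\}$ at its singular points. The principal bundle and $\theta$ are trivial near the cut, so they descend to a principal $\widehat T$-bundle $\widehat{\mathcal Q}\to\mathcal X$ with connection $\theta$.

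Let $\beta:=d\langle\ell,\theta\rangle$. This is a closed invariant form on $\widehat{\mathcal Q}$, and $\xi_{\widehat{\mathcal Q}}\hook\beta=-d\langle\ell,\xi\rangle$ for all $\xi\in V_\R^*$. The right hand side vanishes if $\xi$ is tangent to $T'$. So $\beta$ descends to $\mathcal Q:=\widehat{\mathcal Q}/T'$, where it has moment map $\dev$ for the $T$-action.

We claim that the fibres of $\mathcal Q\to\widetilde B$ are simply connected. The orbifold fundamental group of $\TT/\{\pm1\}$ is generated by point reflections, so the underlying space is simply connected. To obtain $X$, we replace cones by disc bundles over complex projective spaces; hence, $X$ is simply connected too. It remains to show that the Euler class maps $\pi_2(X)$ onto $\pi_1(T)$. Given an element $e$ of a basis of $V^*$, consider the two-torus in $\TT$ spanned by $e$ and the $s$ direction. The curvature has integral $\pm2e$ over it. We may assume that $\eps$ is so small that, in one chosen fibre, each of these finitely many tori meets the balls only in four discs. The image in $X$ of the complement of the removed discs is a sphere with four holes. Its boundary circles lie in the exceptional projective spaces, where the connection is trivial, and we can fill them in there. This gives an element of $\pi_2(X)$ with Euler number $\pm e$, and proves the claim.

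The group $\Gamma$ may not act freely on $\mathcal X$. However, the stabiliser of each $b\in\widetilde B$ is finite and injects into $\GL(q,\Z)$, and so into $\GL(q,\Z/3\Z)$ by Minkowski's lemma. By a theorem of Serre \cite{Se}, this finite group acts freely on a simply connected projective surface $Y$. Let $\omega_Y$ be an invariant K\"ahler form. Then $T\rtimes\Gamma$ acts freely on $\widetilde M:=\mathcal Q\times Y$. Let $\mu$ be the projection to $\widetilde B$, and define
$$\Omega:=\beta+N(\alpha+\omega_Y).$$
Claims (1) and (2) hold for every $N$.

Finally, we show that $\Omega$ is symplectic for large $N$, as in \cite{Th}. On each fibre of $\mu$, the form $\Omega$ descends to the quotient $X\times Y$. By cocompactness, there is an $N$ for which all of these forms on $X\times Y$ are non-degenerate. Let $\zeta$ be a vector in the kernel of $\Omega$. By Claim (1), $\zeta$ is tangent to a fibre of $\mu$. By the choice of $N$, it is then tangent to an orbit, say $\zeta=\xi_{\widetilde M}$. Since $\dev\circ\,\mu$ is a submersion, Claim (1) implies that $\xi=0$.
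\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:affine}]
Let $\widetilde M$ be given by Proposition~\ref{p:affine}. Then $P:=\widetilde M/(T\rtimes\Gamma)$ is a closed Poisson manifold. Its symplectic leaves are the images of the fibres of $\mu$, and so its leaf space is $\widetilde B/\Gamma$.

By symplectic reduction, the form $\Omega\oplus(-\Omega)$ descends to a symplectic form on
$$\mathcal G:=\big(\widetilde M\times_{\widetilde B}\widetilde M\big)/(T\rtimes\Gamma).$$
With the product $[m,m']\cdot[m',m'']=[m,m'']$, this is a symplectic groupoid integrating $P$; compare the gauge construction in \cite{CFM1}. It is compact and Hausdorff. Its source fibres are diffeomorphic to the fibres of $\mu$, and hence are simply connected. So $P$ is of strong compact type.

The integral affine structure on the leaf space is defined by the kernels of the exponential maps of the isotropy groups of $\mathcal G$ \cite{CFM1,CFM2}. The identity component of each isotropy group is $T$, which acts with moment map $\dev\circ\,\mu$. So this lattice is spanned by the differentials of the components of $\dev$, as required.
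\end{proof}

\begin{remark}
If $\widetilde B/\Gamma$ is a manifold, then $\widetilde M/\Gamma$ is a closed symplectic manifold that fibres over it with simply connected fibres, and integral affine coordinates on the base generate free local torus actions. For the circle $\R/\Z$, this is again a free circle action with contractible orbits.
\end{remark}

\end{document}
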